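\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate,hyperref}

\DeclareMathOperator{\VCSP}{VCSP}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pol}{Pol}
\DeclareMathOperator{\feas}{Feas}
\DeclareMathOperator{\opt}{Opt}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\viol}{viol}
\DeclareMathOperator{\ar}{ar}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\e}{\mathrm{e}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Tight exponential lower bounds on SDP relaxations\\ for general-valued CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

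\begin{document}
\maketitle

\begin{abstract}
Thapper and \v{Z}ivn\'y proved that $\VCSP(\Gamma)$ requires linear levels of the Lasserre hierarchy whenever the support of the constraint language $\Gamma$ violates the bounded width condition.

We show that under the same hypothesis \emph{every} SDP relaxation needs size $2^{\Omega(n)}$ on $n$-variable instances, even to reach an additive error of $o(n)$. Hard constraints, if there are any, are enforced up to an error of $2^{-\Omega(n)}$. The bound is optimal up to the constant in the exponent. For finite-valued languages it gives a dichotomy with no error term: either the basic LP is exact, or the smallest exact SDP has size $2^{\Theta(n)}$. The best earlier bound for CSPs, due to Kothari and Lin, is $2^{\Omega(n/\log^2 n)}$ for Max-CSPs whose predicate supports a pairwise uniform distribution.

The proof rests on a theorem that converts a Lasserre lower bound at any level into a lower bound for arbitrary SDPs. It increases the number of variables polynomially in general, and by a constant factor at linear levels. It also gives $2^{\Omega(n)}$ bounds for approximating Max-3XOR and for semidefinite lifts of cut and stable set polytopes.
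\end{abstract}

\section{Introduction}

\subsection{CSPs and exact solvability}

In a general-valued constraint satisfaction problem (VCSP), one assigns labels from a finite domain to $n$ variables so as to minimise a sum of local cost functions. Infinite costs express hard constraints. Fixing the set $\Gamma$ of permitted cost functions, called a constraint language, gives the problem $\VCSP(\Gamma)$. Decision CSPs, Max-CSPs and Vertex Cover are all of this form.

Convex relaxations solve many of these problems exactly. For finite-valued languages, the basic linear programming (LP) relaxation solves every case that is not NP-hard~\cite{TZ16}. For the other languages, one would like to know how large an exact relaxation has to be. An LP with one variable per assignment gives the upper bound $2^{O(n)}$.

\subsection{The size of relaxations}

Lower bounds were first proved for particular hierarchies. Grigoriev~\cite{Gri}, Schoenebeck~\cite{Sch}, Tulsiani~\cite{Tul} and Chan~\cite{Chan} showed that linear equations over finite Abelian groups require linear levels of the Lasserre hierarchy of semidefinite programs (SDPs).

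Chan, Lee, Raghavendra and Steurer~\cite{CLRS} showed how to transfer lower bounds for the Sherali--Adams hierarchy to arbitrary LP relaxations of Max-CSPs. Their bounds are quasi-polynomial, and Kothari, Meka and Raghavendra~\cite{KMR} improved them to $2^{n^{\Omega(1)}}$. For arbitrary SDPs, Lee, Raghavendra and Steurer~\cite{LRS} obtained quasi-polynomial bounds for approximating Max-CSPs, and the bound $2^{\Omega(n^{2/13})}$ for the cut polytope. Very recently, Kothari and Lin~\cite{KL} proved that an SDP needs size $2^{\Omega(n/\log^2n)}$ to beat a random assignment on Max-3XOR, or on any Boolean predicate supporting a pairwise uniform distribution.

\subsection{Bounded width condition}

A language $\Gamma$ determines a set $\supp(\Gamma)$ of operations on its domain. Roughly, these are the operations that can be used to combine assignments without raising their average cost. The bounded width condition (BWC) asks that this set contain operations of weak near-unanimity type of all arities from three on. For decision CSPs, it characterises solvability by local consistency~\cite{BK14}. Definitions are given in Section~\ref{sec:prelim}.

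\subsection{Contributions}

Our starting point is the following dichotomy of Thapper and \v{Z}ivn\'y.

\begin{theorem}[{\cite[Theorem~3.3]{TZ17}, \cite[Theorem~2]{TZ18}}]\label{thm:tz}
Let $\Gamma$ be a general-valued constraint language of finite size. If $\supp(\Gamma)$ satisfies the BWC, then the third level of the Sherali--Adams hierarchy solves $\VCSP(\Gamma)$. Otherwise there is $c>0$ such that, for all large $n$, level $\lfloor cn\rfloor$ of the Lasserre hierarchy fails on some $n$-variable instance.
\end{theorem}

Using~\cite{LRS}, they also excluded SDP relaxations of polynomial size in the second case. Our main result, Theorem~\ref{thm:main}, extends their linear lower bound from the Lasserre hierarchy to \emph{all} SDP relaxations of size at most $2^{cn}$. The failure occurs on instances with at most $n$ constraints and has size $\Omega(n)$. For languages with hard constraints, we allow those constraints an exponentially small error; Remark~\ref{rem:tol} discusses this restriction.

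The main tool is a lifting theorem, Theorem~\ref{thm:lift}. Take an $m$-variable instance that fools level $k$ of the Lasserre hierarchy. We show that every SDP of size $2^{k/2}$ on $O(m^3/k^2)$ variables is fooled, up to an exponentially small error, by a copy of that instance. When $k=\Omega(m)$, the number of variables grows only by a constant factor. Besides Theorem~\ref{thm:main}, this has three consequences.
\begin{itemize}
\item The bound of~\cite{KL} improves to the optimal $2^{\Omega(n)}$.
\item The LP theorem of~\cite{KMR} has an SDP counterpart, valid at all levels.
\item Semidefinite lifts of the cut polytope, and of some stable set polytopes, have size $2^{\Omega(n)}$ on $n$ vertices. For stable sets, the best earlier bound we know of is $2^{\Omega(n/\log n)}$, even for linear lifts~\cite{GJW}.
\end{itemize}

\subsection{Related work}

Planting a small gap instance on a subset of the variables is the method of~\cite{CLRS,LRS}. Kothari and Lin~\cite{KL} combine it with a factorisation of a noisy matrix function. Apart from the logarithmic loss, their general bound~\cite[Theorem~1.11]{KL} contains a factor $2^{-O(m)}$. At level $k=\sqrt m$, for example, it is non-trivial only when the number of variables is exponential in $\sqrt m$.

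The closest work in technique is OpenAI's proof that the perfect matching polytope has no semidefinite lift of size $2^{o(n)}$~\cite{OAI}. The plan of our Section~\ref{sec:lift} is to process blocks of variables one at a time while controlling the Frobenius norm of a weighted Gram matrix. This plan already appears in their Fourier smoothing theorem. That theorem splits the factorisation into branches at each step and loses a factor exponential in the number of blocks. It is not applied to CSPs there, although we expect that it could replace our Lemma~\ref{lem:many} at linear levels, where such a loss is affordable. Our step (Lemma~\ref{lem:one}) uses matrix square roots instead. It has no branching and no loss, which is what makes sublinear levels accessible. A constant-size planting is also used by Part~\cite{Part} to bound nonnegative tensor rank.

The finite-valued and crisp cases of the lower bound in Theorem~\ref{thm:tz} were obtained independently in~\cite{DW} and~\cite{AO}. Our reduction from linear equations uses the algebraic results of~\cite{TZ17}, arranged in the long code form familiar from~\cite{BOP,BBKO}. Gap-preserving reductions of this kind for crisp languages go back to Dalmau and Krokhin~\cite{DK}.

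\section{Preliminaries}\label{sec:prelim}

\subsection{General-valued CSPs}

Fix a finite domain $D$ with $|D|\ge2$, and write $[n]=\{1,\dots,n\}$. A \emph{weighted relation} of arity $p$ is a function $\phi\colon D^p\to\mathbb{Q}\cup\{\infty\}$. The relation $\feas(\phi)$ consists of the tuples of finite value, and $\opt(\phi)$ consists of those among them that minimise $\phi$.

A \emph{language} $\Gamma$ is a finite set of weighted relations, and $\ar(\Gamma)$ is their largest arity. It is \emph{finite-valued} if $\infty$ never occurs. It is \emph{crisp} if only $0$ and $\infty$ occur, in which case we identify $\phi$ with $\feas(\phi)$.

\begin{definition}
An instance $I$ of $\VCSP(\Gamma)$ on $x_1,\dots,x_n$ is a sum $\phi_I=\sum_i\phi_i(\mathbf{x}_i)$ of \emph{constraints}, where $\phi_i\in\Gamma$ and $\mathbf{x}_i$ is a tuple of variables. For an assignment $\sigma\in D^n$, let $\viol_I(\sigma)$ be the number of infinite terms of $\phi_I(\sigma)$, and let $\cost_I(\sigma)$ be the sum of its finite terms. We put $\opt(I)=\min_\sigma\phi_I(\sigma)$.
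\end{definition}

Constraints may be repeated, variables may be repeated within a constraint, and some variables may be unused.

\subsection{Fractional polymorphisms}

An operation $f\colon D^p\to D$ is a \emph{polymorphism} of $\Gamma$ if, applied coordinatewise, it preserves $\feas(\phi)$ for every $\phi\in\Gamma$. The set of polymorphisms is $\pol(\Gamma)$. For a finite set $X$, we regard maps $D^X\to D$ as operations of arity $|X|$.

A \emph{fractional polymorphism} is a probability distribution $\omega$ on $p$-ary polymorphisms such that
\[
\E_{f\sim\omega}\phi(f(\mathbf{a}_1,\dots,\mathbf{a}_p))\le\frac1p\sum_{i=1}^p\phi(\mathbf{a}_i)
\]
for all $\phi\in\Gamma$ and $\mathbf{a}_1,\dots,\mathbf{a}_p\in\feas(\phi)$. The set $\supp(\Gamma)$ consists of the operations that have positive probability in some fractional polymorphism.

\begin{definition}
A set of operations satisfies the \emph{BWC} if for every $p\ge3$ it has a $p$-ary member $f$, not necessarily idempotent, with
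\begin{equation}\label{eq:wnu}
f(y,x,\dots,x)=f(x,y,x,\dots,x)=\dots=f(x,\dots,x,y)\qquad\text{for all }x,y\in D.
\end{equation}
\end{definition}

\begin{lemma}[{\cite[Lemma~2.9]{TZ17}}]\label{lem:kill}
If $f\in\pol(\Gamma)\setminus\supp(\Gamma)$, then there is an instance $J$ of $\VCSP(\Gamma)$ such that $f$ does not preserve $\opt(\phi_J)$.
\end{lemma}

\subsection{Interpreting linear equations}

For an Abelian group $G$ and $a\in G$, let $\Lambda_a=\{(g_1,g_2,g_3)\in G^3: g_1+g_2+g_3=a\}$. We use the following result of~\cite{TZ17}, which is deduced there from~\cite{ABD,KKVW}.

\begin{theorem}[{\cite[Theorem~5.4]{TZ17}}]\label{thm:interp}
Let $\Delta$ be a finite crisp language on a domain $D'$ that contains all singleton unary relations, and suppose that $\pol(\Delta)$ violates the BWC. Then there are a non-trivial finite Abelian group $G$, a set $S\subseteq(D')^d$ and a surjection $\psi\colon S\to G$ with the following property. The relation $S$ and all the relations $\psi^{-1}(\Lambda_a)\subseteq S^3$ are primitive positive definable from $\Delta$, and hence are preserved by $\pol(\Delta)$.
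\end{theorem}

\section{Lower Bounds on SDP Relaxations}

\subsection{Lasserre SDP Hierarchy}

A function on $D^m$ has \emph{degree} at most $k$ if it is a sum of functions that each depend on at most $k$ coordinates.

\begin{definition}
A \emph{pseudo-expectation of level $k$} on $D^m$ is a linear functional $\pE$ on the real functions on $D^m$ such that $\pE1=1$ and $\pE f^2\ge0$ for all $f$ of degree at most $k$.
\end{definition}

An indicator function is its own square. Hence, on the functions of any fixed $k$ coordinates, $\pE$ is the expectation under a probability distribution.

For $k\ge\ar(\Gamma)$, the value $\opt_{\rm Las}(I,k)$ of the $k$th Lasserre level is the minimum of $\pE\cost_I$ over the pseudo-expectations of level $k$ with $\pE\viol_I=0$. The vector formulation of level $k$ used in~\cite{Tul,TZ18} lies between our levels $k$ and $2k$, so the choice of formulation only affects constants.

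\begin{theorem}[{\cite[Appendix~D]{Chan}; see also~\cite{Gri,Sch,Tul}}]\label{thm:chan}
Let $G$ be a non-trivial finite Abelian group and let $\varepsilon>0$. There are $\gamma\in(0,1)$ and an integer $L\ge1$ such that, for all large $\ell$, there is a system of $L\ell$ equations in $z_1,\dots,z_\ell$, each of the form $z_{i_1}+z_{i_2}+z_{i_3}=a$ with $i_1,i_2,i_3$ distinct, for which
\begin{enumerate}[(i)]
\item every assignment satisfies at most a $1/|G|+\varepsilon$ fraction of the equations;
\item some pseudo-expectation of level $\lfloor\gamma\ell\rfloor$ on $G^\ell$ gives value $1$ to the indicator of every equation.
\end{enumerate}
\end{theorem}

\subsection{Arbitrary SDP Relaxations}

A \emph{spectrahedron of size $r$} is the intersection of an affine subspace with the cone of real positive semidefinite (psd) $r\times r$ matrices. A \emph{semidefinite lift} of a polytope is a spectrahedron together with an affine map from it onto the polytope.

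\begin{definition}\label{def:sdp}
An \emph{SDP relaxation} $\cR$ of size $r$ for the $n$-variable instances of $\VCSP(\Gamma)$ consists of a spectrahedron $\cS$ of size $r$, a point $Y_\sigma\in\cS$ for each $\sigma\in D^n$, and, for each instance $I$, affine functions $w_I$ and $u_I$ with
\[
w_I(Y_\sigma)=\cost_I(\sigma),\qquad u_I(Y_\sigma)=\viol_I(\sigma)\qquad\text{for all }\sigma\in D^n.
\]
Its value on $I$ with \emph{tolerance} $\delta\ge0$ is
\[
\opt_\cR(I,\delta)=\inf\{w_I(Y): Y\in\cS,\ u_I(Y)\le\delta\}.
\]
\end{definition}

For finite-valued $\Gamma$ we take $u_I=0$ and omit $\delta$. This is the model of~\cite{LRS,KL}, and we say that $\cR$ is \emph{exact} if $\opt_\cR(I)=\opt(I)$ for all $I$.

No symmetry, uniformity or bound on the coefficients is assumed. LPs are the case of diagonal matrices, and the Sherali--Adams and Lasserre relaxations fit the definition. So does the simplex of all probability distributions on $D^n$. It has size $|D|^n$, and for $\delta<1$ its error on an instance with $t$ constraints is $O(\delta t)$.

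\subsection{Main Results}

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a general-valued constraint language of finite size such that $\supp(\Gamma)$ violates the BWC. There is $c>0$ such that the following holds for all large $n$. For every SDP relaxation $\cR$ of size at most $2^{cn}$ for the $n$-variable instances of $\VCSP(\Gamma)$, there are an instance $I$ with at most $n$ constraints and a number $v$ such that
\begin{enumerate}[(a)]
\item every assignment $\sigma$ with $\viol_I(\sigma)\le cn$ has $\cost_I(\sigma)\ge v+cn$, and so $\opt(I)\ge v+cn$;
\item $\opt_\cR(I,2^{-cn})\le v$;
\item $\opt_{\rm Las}(I,\lfloor cn\rfloor)\le v$.
\end{enumerate}
\end{theorem}

Parts (a) and (c) contain the lower bound of Theorem~\ref{thm:tz}, so the conclusion holds for exactly those languages whose support violates the BWC. The principal new assertion is (b).

\begin{remark}\label{rem:tol}
For languages with hard constraints, we do not prove (b) with tolerance $0$. For a crisp language, such a result would give superpolynomial lower bounds for monotone linear programming gates. That problem is posed in~\cite{OP,Hru}; see also~\cite{Part}. Part (c), and all the corollaries below, involve no tolerance.
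\end{remark}

To state the lifting theorem, arrange $mq$ variables $x_{i,j}$ in $m$ rows of length $q$. A tuple $\bj\in[q]^m$ selects one variable from each row. For $\sigma\in D^{m\times q}$, put $\sigma_\bj=(\sigma_{1,j_1},\dots,\sigma_{m,j_m})$.

\begin{theorem}\label{thm:lift}
Let $1\le k\le m$ and $q\ge(2|D|m/k)^2$. Let $\pE$ be a pseudo-expectation of level $k$ on $D^m$, and let $Y_\sigma$, $\sigma\in D^{m\times q}$, be any real psd $r\times r$ matrices. Put
\[
\eta=r\left(\frac{2\e|D|m}{k\sqrt q}\right)^{k/2}.
\]
Then there are $\bj\in[q]^m$, a probability distribution $\nu$ on $D^m$, and real numbers $\mu(\sigma)$ with sum $1$, such that $Y=\sum_\sigma\mu(\sigma)Y_\sigma$ is psd and
\begin{equation}\label{eq:lift}
\sum_\sigma\mu(\sigma)f(\sigma_\bj)=\frac{\pE f+\eta\E_\nu f}{1+\eta}\qquad\text{for every $f$ of degree at most $2k$.}
\end{equation}
In particular, $\eta\le r2^{-k}$ if $q\ge(8\e|D|m/k)^2$.
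\end{theorem}

The proof is in Section~\ref{sec:lift}. To apply the theorem to a relaxation $\cR$ on $n\ge mq$ variables, name $mq$ of the variables $x_{i,j}$ and give the others a fixed label. For an $m$-variable instance $I$, let $I^\bj$ be its copy on $x_{1,j_1},\dots,x_{m,j_m}$. The matrix $Y$ is psd and is an affine combination of points of $\cS$, so $Y\in\cS$. If $k\ge\ar(\Gamma)$, then~\eqref{eq:lift} gives
\begin{equation}\label{eq:use}
w_{I^\bj}(Y)=\frac{\pE\cost_I+\eta\E_\nu\cost_I}{1+\eta},\qquad
u_{I^\bj}(Y)=\frac{\pE\viol_I+\eta\E_\nu\viol_I}{1+\eta}.
\end{equation}

\begin{corollary}\label{cor:fv}
Let $\Gamma$ be a finite-valued language of finite size. Either the basic LP relaxation solves $\VCSP(\Gamma)$, or the least size of an exact SDP relaxation for its $n$-variable instances is $2^{\Theta(n)}$.
\end{corollary}

\begin{proof}
If the basic LP fails, then $\VCSP(\Gamma)$ requires linear Lasserre levels by~\cite[Corollary~3]{TZ18}. By Theorem~\ref{thm:tz}, $\supp(\Gamma)$ violates the BWC. Theorem~\ref{thm:main} gives the lower bound, and the simplex gives the upper bound.
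\end{proof}

The next corollary compares the Lasserre hierarchy with arbitrary SDPs at every level.

\begin{corollary}\label{cor:univ}
There is $C=C(|D|)$ with the following property. Let $\Gamma$ take values in $[0,1]$, let $I$ be an instance with $m$ variables and $t$ constraints, and let $\ar(\Gamma)\le k\le m$. For every SDP relaxation $\cR$ of size $r$ on $n$ variables, there is a copy $I'$ of $I$ with
\[
\opt_\cR(I')-\opt_{\rm Las}(I,k)\le
\begin{cases}
t\,r\,2^{-k}&\text{if }n\ge Cm^3/k^2,\\
t\,r\,n^{-k/10}&\text{if }n\ge\max\{m^6,C\}.
\end{cases}
\]
\end{corollary}

\begin{proof}
Take an optimal $\pE$ and $q=\lfloor n/m\rfloor$. By~\eqref{eq:use}, the difference is at most $t\eta$. In the first case, $q\ge(8\e|D|m/k)^2$ if $C$ is large enough. In the second case, $m\le n^{1/6}$ and $q\ge n^{5/6}/2$. Hence $2\e|D|m/(k\sqrt q)\le2\sqrt2\,\e|D|n^{-1/4}$, which is at most $n^{-1/5}$ for $n\ge C$.
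\end{proof}

\begin{corollary}\label{cor:xor}
Let $G$ be a non-trivial finite Abelian group and let $\varepsilon>0$. Consider the problem of satisfying as many equations $x+y+z=a$ over $G$ as possible. There is $c>0$ such that, for large $n$, every SDP relaxation of size at most $2^{cn}$ has an $n$-variable instance on which the optimal fraction is at most $1/|G|+\varepsilon$ and the relaxation reports at least $1-2^{-cn}$.
\end{corollary}

\begin{proof}
Charge $1$ for each unsatisfied equation. Apply Corollary~\ref{cor:univ} to the system of Theorem~\ref{thm:chan} on $m=\lfloor\gamma^2n/(4C)\rfloor$ variables, with $k=\lfloor\gamma m\rfloor\ge\gamma m/2$. Then $n\ge Cm^3/k^2$ and $k=\Omega(n)$. Choose $c$ so that $2cn\le k$.
\end{proof}

Replacing Theorem~\ref{thm:chan} by the linear-level bound of~\cite[Corollary~1.3]{BCK} gives size $2^{\Omega(n)}$ in the same way for all the predicates covered by~\cite[Theorem~1.1]{KL}.

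\begin{corollary}\label{cor:poly}
Every semidefinite lift of the cut polytope of $K_n$ has size $2^{\Omega(n)}$. The same holds for the stable set polytopes of some family of $n$-vertex graphs.
\end{corollary}

\begin{proof}
Let $\phi(x,y)$ on $\{0,1\}$ be $1$ if $x=y$ and $0$ otherwise. A lift of the cut polytope gives an exact relaxation of $\VCSP(\{\phi\})$, by taking $Y_\sigma$ to be any preimage of the cut defined by $\sigma$. The basic LP fails on a triangle, so Corollary~\ref{cor:fv} applies.

For stable sets we use the conflict graph of~\cite{FGLSS}. Take the system of Theorem~\ref{thm:chan} over $\mathbb{Z}_2$, with $\varepsilon=1/4$ and $m$ variables. Put $k=\lfloor\gamma m\rfloor$ and $q=\lceil(16\e m/k)^2\rceil=O(1)$. For each equation, on $z_{i_1},z_{i_2},z_{i_3}$ say, each $(j_1,j_2,j_3)\in[q]^3$, and each solution $(g_1,g_2,g_3)$ of the equation, create a vertex representing the partial assignment $x_{i_p,j_p}=g_p$ ($p=1,2,3$). Join two vertices if their partial assignments conflict. There are $4q^3Lm=\Theta(m)$ vertices, and other orders are obtained by adding isolated vertices.

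Consider a lift of size $r$. The vertices that agree with an assignment $\sigma$ form a stable set; let $Y_\sigma$ be a preimage of it. Take $\bj$ and $Y$ from Theorem~\ref{thm:lift}. Let $W$ be the affine function that sums the coordinates of the vertices all of whose variables are selected by $\bj$. In a stable set, such vertices belong to distinct equations that can be satisfied simultaneously. Hence $W\le3Lm/4$ on the lift. On the other hand, $W(Y_\sigma)$ is the number of equations satisfied by $\sigma_\bj$, so~\eqref{eq:lift} gives $W(Y)\ge Lm/(1+\eta)$. Thus $1/3\le\eta\le r2^{-k}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We need Lasserre gap instances over $\Gamma$ in which the number of constraints and the gap are both linear. Theorem~\ref{thm:tz} does not bound these quantities, so we construct the instances directly. The first step is to decode polymorphisms into group elements.

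Let $\pi_1,\pi_2,\pi_3\colon\Lambda_a\to G$ be the coordinate projections. For $F\colon D^{\Lambda_a}\to D$, define $F_p\colon D^G\to D$ by $F_p(u)=F(u\circ\pi_p)$. If $F$ is a polymorphism, then so is each $F_p$.

\begin{lemma}\label{lem:decode}
Let $\Delta$ be a finite crisp language on $D$ such that $\pol(\Delta)$ violates the BWC. There are a non-trivial finite Abelian group $G$ and a map $\xi$ from the polymorphisms $D^G\to D$ of $\Delta$ to $G$ such that
\[
(\xi(F_1),\xi(F_2),\xi(F_3))\in\Lambda_a
\]
for every $a\in G$ and every polymorphism $F\colon D^{\Lambda_a}\to D$ of $\Delta$.
\end{lemma}

\begin{proof}
Choose a unary polymorphism $\rho$ whose image $D'$ is as small as possible. It permutes $D'$, so after replacing it by a power we may assume that it fixes $D'$ pointwise. Let $\Delta'$ consist of the restrictions to $D'$ of the relations of $\Delta$, together with the singleton unary relations on $D'$. If $f\in\pol(\Delta')$ satisfies~\eqref{eq:wnu}, then so does the polymorphism $f(\rho(x_1),\dots,\rho(x_p))$ of $\Delta$. Hence $\pol(\Delta')$ violates the BWC. Take $G,d,S,\psi$ from Theorem~\ref{thm:interp}.

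Let $f\in\pol(\Delta)$. By the minimality of $D'$, the map $\tau_f(x)=\rho(f(x,\dots,x))$ is a permutation of $D'$. It preserves the restricted relations, and so does its inverse, which is a power of it. Therefore the restriction $f^\circ$ of $\tau_f^{-1}\circ\rho\circ f$ to $D'$ is idempotent and belongs to $\pol(\Delta')$.

Choose $\iota\colon G\to S$ with $\psi\circ\iota=\mathrm{id}$, and let $\iota_1,\dots,\iota_d\in(D')^G$ be its coordinates. Define
\[
\xi(f)=\psi\bigl(f^\circ(\iota_1),\dots,f^\circ(\iota_d)\bigr).
\]
This makes sense because $f^\circ$ preserves $S$.

Now let $F$ be as in the statement. Since $\tau_{F_p}=\tau_F$, we have $F_p^\circ(u)=F^\circ(u\circ\pi_p)$. Apply $F^\circ$ coordinatewise to the tuples $(\iota(g_1),\iota(g_2),\iota(g_3))\in\psi^{-1}(\Lambda_a)$, indexed by $(g_1,g_2,g_3)\in\Lambda_a$. The result lies in $\psi^{-1}(\Lambda_a)$, and its image under $\psi$ is $(\xi(F_1),\xi(F_2),\xi(F_3))$.
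\end{proof}

\begin{lemma}\label{lem:gap}
Suppose that $\supp(\Gamma)$ violates the BWC. There is $\varepsilon\in(0,1)$ such that, for all large $m$, there are an instance $I$ of $\VCSP(\Gamma)$ with $m$ variables and at most $m$ constraints, and a number $v$, for which
\begin{enumerate}[(i)]
\item $\viol_I(\sigma)\le\varepsilon m$ implies $\cost_I(\sigma)\ge v+\varepsilon m$;
\item some pseudo-expectation of level $\lceil\varepsilon m\rceil$ satisfies $\pE\viol_I=0$ and $\pE\cost_I\le v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an arity, at least three, at which no member of $\supp(\Gamma)$ satisfies~\eqref{eq:wnu}. For each $f\in\pol(\Gamma)$ of this arity that satisfies~\eqref{eq:wnu}, take an instance $J$ from Lemma~\ref{lem:kill}. Each $J$ has a finite optimum, because the empty relation is preserved by every operation. As in~\cite[Lemma~1]{TZ18}, let $\Delta$ consist of the finitely many relations $\opt(\phi_J)$ and the relations $\feas(\phi)$, $\phi\in\Gamma$. Then $\pol(\Delta)$ violates the BWC.

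Take $G$ and $\xi$ from Lemma~\ref{lem:decode}. Take a system of $L\ell$ equations from Theorem~\ref{thm:chan} such that every assignment fails at least a quarter of them. For an equation $h$, let $\Lambda(h)\subseteq G^3$ be its solution set and let $z_h=(z_{i_1},z_{i_2},z_{i_3})$ be its tuple of variables.

\medskip\noindent\emph{Variables.}
Introduce a variable $y_{i,u}$ for each $i\in[\ell]$ and $u\in D^G$. When $u$ is a constant function, use the same variable for all $i$. For each equation $h$ and each $w\in D^{\Lambda(h)}$, let $y'_{h,w}$ denote $y_{i_p,u}$ if $w=u\circ\pi_p$ for some $p$ and $u$, and a new variable otherwise. This is unambiguous. Indeed, any two of the projections map $\Lambda(h)$ onto $G^2$, so $w$ has two such representations only if it is constant.

\medskip\noindent\emph{Constraints.}
Let $h$ be an equation and let $R\in\Delta$ have arity $b$. For all $w_1,\dots,w_b\in D^{\Lambda(h)}$ such that $(w_1(g),\dots,w_b(g))\in R$ for every $g\in\Lambda(h)$, we form the \emph{requirement}
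\[
(y'_{h,w_1},\dots,y'_{h,w_b})\in R .
\]
An assignment $\sigma$ meets all the requirements of $h$ if and only if $w\mapsto\sigma(y'_{h,w})$ is a polymorphism of $\Delta$. A requirement with $R=\feas(\phi)$ contributes one constraint $\phi$ on its variables. A requirement with $R=\opt(\phi_J)$ contributes $M$ copies of $J$ on its variables, where the constant $M$ is chosen below. These constraints form $I$.

Let $P$ bound the number of requirements per equation, the absolute values of the finite values in $\Gamma$, and all the functions $|\cost_J|$. Choose $\kappa>0$ such that, for each $J$, every non-optimal assignment of finite value has cost at least $\opt(J)+\kappa$. Neither constant depends on $M$ or $\ell$. Let $v_0$ be the sum of $M\opt(J)$ over the requirements of the second kind. The requirements of the first kind contribute at most $P^2L\ell$ in absolute value to the cost of any assignment. Put $v=v_0+P^2L\ell$.

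\medskip\noindent\emph{Soundness.}
Choose $\beta>0$ with $\kappa(L/4-\beta)-2P\beta\ge\kappa L/8$. Then choose $M$ with $M\kappa L/8\ge2P^2L+1$.

Let $\viol_I(\sigma)\le\beta\ell$. Put $f_i(u)=\sigma(y_{i,u})$. Set $z_i=\xi(f_i)$ if $f_i\in\pol(\Delta)$, and $z_i=0$ otherwise. By Lemma~\ref{lem:decode}, $z$ satisfies every equation whose requirements are all met by $\sigma$. Hence at least $L\ell/4$ requirements fail.

At most $\beta\ell$ requirements contribute a constraint of infinite value. Each of these that is of the second kind has cost at least $M(\opt(J)-2P)$. Every other failed requirement is of the second kind and has cost at least $M(\opt(J)+\kappa)$. Therefore
\[
\cost_I(\sigma)\ge v_0-P^2L\ell+M\kappa(L/4-\beta)\ell-2MP\beta\ell\ge v+\ell .
\]

\medskip\noindent\emph{Completeness.}
For $z\in G^\ell$, define an assignment $T(z)$ as follows. It sends $y_{i,u}$ to $u(z_i)$. It sends a new variable $y'_{h,w}$ to $w(z_h)$ if $z_h\in\Lambda(h)$, and to a fixed label otherwise. Each coordinate of $T$ depends on at most three coordinates of $z$. So if $\pE_0$ is the pseudo-expectation of Theorem~\ref{thm:chan}, then $\pE f=\pE_0(f\circ T)$ is a pseudo-expectation of level $\lfloor\gamma\ell/3\rfloor$.

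For a fixed $h$, the labels that $T(z)$ gives to the variables $y'_{h,w}$ depend only on $z_h$. If $z_h\in\Lambda(h)$, they equal $w(z_h)$ for all $w$, and so they meet all the requirements of $h$. On functions of $z_h$, the functional $\pE_0$ is the expectation under a distribution supported on $\Lambda(h)$. Summing over $h$ gives $\pE\viol_I=0$ and $\pE\cost_I\le v$.

\medskip
Finally, $I$ has at most $N\ell$ variables and at most $N\ell$ constraints, for a constant $N$. Take $\ell=\lfloor m/N\rfloor$, add unused variables, and choose $\varepsilon$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\varepsilon$ from Lemma~\ref{lem:gap} and put
\[
q=\lceil(8\e|D|/\varepsilon)^2\rceil,\qquad c=\frac{\varepsilon}{8q},\qquad m=\lfloor n/q\rfloor,\qquad k=\lceil\varepsilon m\rceil .
\]
For large $n$ we have $k\ge\varepsilon m\ge4cn$ and $k\ge\ar(\Gamma)$. Let $I_0$, $v_0$ and $\pE$ be the instance, number and pseudo-expectation of Lemma~\ref{lem:gap}. Apply Theorem~\ref{thm:lift} to $\cR$, so that $\eta\le2^{cn-k}\le2^{-3cn}$. Put $I=I_0^\bj$ and $v=v_0+1$.

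Part (a) follows from Lemma~\ref{lem:gap}(i), because $\varepsilon m\ge cn+1$. For (c), evaluate $\pE$ on the selected variables and give the other variables a fixed label.

For (b), let $B$ bound the absolute values of the finite values in $\Gamma$. Since $\pE$ is a true expectation on the variables of each constraint, both $|\pE\cost_{I_0}|$ and $|\E_\nu\cost_{I_0}|$ are at most $Bm$. By~\eqref{eq:use}, the point $Y\in\cS$ satisfies
\[
u_I(Y)\le\eta m\le2^{-cn},\qquad w_I(Y)\le v_0+2Bm\eta\le v
\]
for large $n$.
\end{proof}

\section{A Lifting Scheme}\label{sec:lift}

This section proves Theorem~\ref{thm:lift}. We first show that, for a suitable $\bj$, the conditional expectation of a psd matrix function given $\sigma_\bj$ is a Hermitian square whose terms are damped exponentially in their degree. A pseudo-expectation is nonnegative on the low-degree part of this square, and the remainder is small.

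Matrices may be complex, $\|\cdot\|$ is the Frobenius norm, and expectations are uniform unless stated otherwise. Put $s=|D|$ and $\theta=q^{-1/4}$, and identify $D$ with $\mathbb{Z}_s$ in any way. For $t\in\mathbb{Z}_s$, let $\chi_t(a)=\exp(2\pi\mathrm{i}ta/s)$. Let $|t|$ be $0$ if $t=0$ and $1$ otherwise. For $a\in D$, define the column vector
\[
\mathbf{v}(a)=\bigl(\theta^{|t|}\chi_t(a)\bigr)_{t\in\mathbb{Z}_s}.
\]
We write $\mathrm{Id}_N$ for the identity matrix of order $N$.

\begin{lemma}\label{lem:sqrt}
If $B$ and $R$ are psd, then $\|(B-R)R\|\le\|B^2-R^2\|$.
\end{lemma}

\begin{proof}
Take orthonormal eigenbases $(f_l)$ of $B$ and $(g_i)$ of $R$, with eigenvalues $\beta_l,\rho_i\ge0$. Then
\[
f_l^*(B-R)Rg_i=(\beta_l-\rho_i)\rho_i\,f_l^*g_i,\qquad
f_l^*(B^2-R^2)g_i=(\beta_l-\rho_i)(\beta_l+\rho_i)\,f_l^*g_i .
\]
The first number has absolute value at most that of the second. Square and sum over $l$ and $i$.
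\end{proof}

The next lemma treats a single variable.

\begin{lemma}\label{lem:one}
Let $A_a$, $a\in D$, be psd matrices of order $N$, and let $A=\E_aA_a$. There is a psd matrix $K$ of order $sN$ such that
\[
(\mathbf{v}(a)\otimes\mathrm{Id}_N)^*K(\mathbf{v}(a)\otimes\mathrm{Id}_N)=A_a\quad\text{for all }a\in D,
\]
and $\|K\|^2\le\|A\|^2+q\E_a\|A_a-A\|^2$.
\end{lemma}

\begin{proof}
Put $B_a=A_a^{1/2}$ and $\widehat B_t=\E_a\overline{\chi_t(a)}B_a$. Let $C$ be the $N\times sN$ matrix with blocks $\theta^{-|t|}\widehat B_t$, $t\in\mathbb{Z}_s$. Fourier inversion gives $C(\mathbf{v}(a)\otimes\mathrm{Id}_N)=B_a$. So $K=C^*C$ satisfies the required identity.

Let $V=\E_a(B_a-\widehat B_0)^2=A-\widehat B_0^{\,2}$, so that $0\preceq V\preceq A$. By Parseval's identity, $\sum_t\widehat B_t\widehat B_t^*=A$. Hence
\[
CC^*=\widehat B_0^{\,2}+\sqrt q\,V=A+(\sqrt q-1)V .
\]
We have $\|C^*C\|=\|CC^*\|$ and $\tr(V^2)\le\tr(AV)$. Therefore
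\begin{equation}\label{eq:K}
\|K\|^2=\|A\|^2+2(\sqrt q-1)\tr(AV)+(\sqrt q-1)^2\tr(V^2)\le\|A\|^2+(q-1)\tr(AV).
\end{equation}
Now let $R=A^{1/2}$. Then $\E_a(B_a-R)^2=V+(\widehat B_0-R)^2\succeq V$. By Lemma~\ref{lem:sqrt},
\[
\tr(AV)\le\E_a\tr\bigl(R(B_a-R)^2R\bigr)=\E_a\|(B_a-R)R\|^2\le\E_a\|A_a-A\|^2 .
\]
Substituting this into~\eqref{eq:K} proves the lemma.
\end{proof}

The factor $q$ in Lemma~\ref{lem:one} is cancelled by averaging over the $q$ variables in a row. We can therefore repeat the step with no increase in norm.

\begin{lemma}\label{lem:many}
Let $Q(\sigma)$, $\sigma\in D^{m\times q}$, be psd matrices of order $N$. There are $\bj\in[q]^m$ and a psd matrix $K$ of order $s^mN$ such that $\|K\|^2\le\E_\sigma\|Q(\sigma)\|^2$ and
\[
\E[Q(\sigma)\mid\sigma_\bj=z]=\Phi(z)^*K\Phi(z)\quad\text{for all }z\in D^m,
\]
where $\Phi(z)=\mathbf{v}(z_m)\otimes\dots\otimes\mathbf{v}(z_1)\otimes\mathrm{Id}_N$.
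\end{lemma}

\begin{proof}
We use induction on $m$, for all $N$ at once. For $m=0$, take $K=Q$.

For $m\ge1$, write $\sigma=(\zeta,\tau)$, where $\zeta\in D^q$ is the first row. For each $\tau$, put
\[
A(\tau)=\E_\zeta Q(\zeta,\tau),\qquad A_{j,a}(\tau)=\E_\zeta[Q(\zeta,\tau)\mid\zeta_j=a].
\]
The constant functions of $\zeta$ and the $q$ spaces of mean-zero functions of a single $\zeta_j$ are mutually orthogonal. The projections of $Q(\cdot,\tau)$ onto them are $A(\tau)$ and $A_{j,\zeta_j}(\tau)-A(\tau)$, $j\in[q]$. Bessel's inequality gives
\begin{equation}\label{eq:bessel}
\|A(\tau)\|^2+\sum_{j=1}^q\E_a\|A_{j,a}(\tau)-A(\tau)\|^2\le\E_\zeta\|Q(\zeta,\tau)\|^2 .
\end{equation}

For each $j$ and $\tau$, let $Q_j(\tau)$ be the psd matrix of order $sN$ that Lemma~\ref{lem:one} provides for the family $(A_{j,a}(\tau))_{a\in D}$. The average of $\|Q_j(\tau)\|^2$ over $j$ is at most the left-hand side of~\eqref{eq:bessel}. Averaging over $\tau$ as well, we find an index $j_1$ with
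\[
\E_\tau\|Q_{j_1}(\tau)\|^2\le\E_\sigma\|Q(\sigma)\|^2 .
\]

Apply the induction hypothesis to $Q_{j_1}$, with $sN$ in place of $N$. We obtain $\bj'=(j_2,\dots,j_m)$ and a psd matrix $K$ that satisfies the norm bound. Put $\bj=(j_1,\bj')$, $z'=(z_2,\dots,z_m)$ and $U=\mathbf{v}(z_1)\otimes\mathrm{Id}_N$. Then
\begin{align*}
\E[Q(\sigma)\mid\sigma_\bj=z]
&=\E_\tau[A_{j_1,z_1}(\tau)\mid\tau_{\bj'}=z']\\
&=U^*\,\E_\tau[Q_{j_1}(\tau)\mid\tau_{\bj'}=z']\,U
=\Phi(z)^*K\Phi(z).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
\emph{Normalising the matrices.}
We use the determinant argument of Kiefer and Wolfowitz~\cite{KW}. Restrict all the $Y_\sigma$ to the sum of their ranges, which we may assume to be non-zero. Their average is then positive definite. Let $Y_\star=\sum_\sigma\mu_\star(\sigma)Y_\sigma$ be a convex combination of largest determinant. The derivative of $\log\det$ at $Y_\star$ in the direction $Y_\sigma-Y_\star$ is non-positive, so $\tr(Y_\star^{-1}Y_\sigma)\le r$. Hence the psd matrices
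\[
Q(\sigma)=Y_\star^{-1/2}Y_\sigma Y_\star^{-1/2}
\]
satisfy $\|Q(\sigma)\|\le\tr Q(\sigma)\le r$. Lemma~\ref{lem:many} provides $\bj$ and $K$ with $\|K\|\le r$.

\medskip\noindent\emph{Normalising the pseudo-expectation.}
For $\alpha\in\mathbb{Z}_s^m$, put $\chi_\alpha(z)=\prod_i\chi_{\alpha_i}(z_i)$ and $|\alpha|=\sum_i|\alpha_i|$. Extend $\pE$ complex-linearly. Then $\pE|f|^2\ge0$ for every complex $f$ of degree at most $k$.

Compose $\pE$ with the orthogonal projection onto the functions of degree at most $2k$. This changes none of its values on those functions, so we may assume that $\pE\chi_\alpha=0$ for $|\alpha|>2k$. Every other character is a product of two characters of degree at most $k$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:char}
|\pE\chi_\alpha|\le1\qquad\text{for all }\alpha .
\end{equation}

\medskip\noindent\emph{Approximate positivity.}
Write $K$ in blocks $K_{\alpha\beta}$, $\alpha,\beta\in\mathbb{Z}_s^m$, and apply $\pE$ entrywise to the identity of Lemma~\ref{lem:many}:
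\[
\widetilde Q:=\pE_z\,\E[Q(\sigma)\mid\sigma_\bj=z]=\sum_{\alpha,\beta}\theta^{|\alpha|+|\beta|}\,\pE[\overline{\chi_\alpha}\chi_\beta]\,K_{\alpha\beta}.
\]
Let $Q_0$ be the sum of the terms with $|\alpha|\le k$ and $|\beta|\le k$. Since $K$ is psd, we can write $K_{\alpha\beta}=Z_\alpha^*Z_\beta$. For every vector $\mathbf{u}$,
\[
\mathbf{u}^*Q_0\mathbf{u}=\pE\,\Bigl\|\sum_{|\alpha|\le k}\theta^{|\alpha|}\chi_\alpha Z_\alpha\mathbf{u}\Bigr\|^2\ge0 .
\]
So $Q_0$ is psd.

Every remaining term has $|\alpha|+|\beta|>k$. Put $\lambda=k\sqrt q/(2sm)$, which is at least $1$ by hypothesis. Then
\[
\sum_{|\alpha|+|\beta|>k}\theta^{2(|\alpha|+|\beta|)}
\le\lambda^{-k}\bigl(1+(s-1)\lambda\theta^2\bigr)^{2m}
\le\lambda^{-k}\exp(2ms\lambda/\sqrt q)=(\e/\lambda)^k .
\]
By~\eqref{eq:char}, the triangle inequality and the Cauchy--Schwarz inequality,
\[
\|\widetilde Q-Q_0\|\le\sum_{|\alpha|+|\beta|>k}\theta^{|\alpha|+|\beta|}\|K_{\alpha\beta}\|\le\|K\|\,(\e/\lambda)^{k/2}\le\eta .
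\]
It follows that $\widetilde Q+\eta\,\mathrm{Id}$ is psd.

\medskip\noindent\emph{The affine combination.}
Let $\mathbf{1}_z$ be the indicator function of $z\in D^m$, and put $\widetilde\mu(\sigma)=s^{-m(q-1)}\,\pE\mathbf{1}_{\sigma_\bj}$. Each $z$ equals $\sigma_\bj$ for exactly $s^{m(q-1)}$ assignments $\sigma$. Hence $\sum_\sigma\widetilde\mu(\sigma)f(\sigma_\bj)=\pE f$ for all $f$, and $\sum_\sigma\widetilde\mu(\sigma)Q(\sigma)=\widetilde Q$.

Define $\mu=(\widetilde\mu+\eta\mu_\star)/(1+\eta)$, and let $\nu$ be the distribution of $\sigma_\bj$ under $\mu_\star$. Then~\eqref{eq:lift} holds, and the case $f=1$ shows that $\mu$ sums to $1$. Finally,
\[
\sum_\sigma\mu(\sigma)Y_\sigma=\frac1{1+\eta}\,Y_\star^{1/2}\bigl(\widetilde Q+\eta\,\mathrm{Id}\bigr)Y_\star^{1/2}
\]
is psd, as required.
\end{proof}

\end{document}
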